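\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\G}{\mathbb{G}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bk}{\mathbf{k}}
\renewcommand{\phi}{\varphi}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Cor}{\operatorname{Cor}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cyc}{\operatorname{cyc}}
\newcommand{\Nrd}{\operatorname{Nrd}}
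\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\HSpin}{\operatorname{HSpin}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\ad}{{\operatorname{ad}}}
\newcommand{\ssc}{{\operatorname{sc}}}
\newcommand{\tto}{\dashrightarrow}

\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{qn}{Question}

\newcounter{spec}
\newenvironment{thlist}{\begin{list}{\rm{(\roman{spec})}}%
{\usecounter{spec}\labelwidth=20pt\itemindent=0pt\labelsep=10pt}}%
{\end{list}}

\begin{document}
\title[Descent of torsors]{Descent of torsors and the parity of Galois closures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We determine which families of finite extensions of a field of characteristic zero detect
isomorphisms of torsors under classical groups after every base change. The degrees must be
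coprime, and one of the extensions must have a Galois closure of odd degree.
\end{abstract}
\maketitle

\tableofcontents

\section{Main results} Let $k$ be a field of characteristic $0$, let $k_1,\dots,k_r$ be finite
extensions of $k$ and let $L=\prod k_i$. For an extension $F/k$ and a connected linear algebraic
$F$-group $G$, consider the restriction map
\begin{equation}\label{res}
H^1(F,G)\to H^1(F\otimes_k L,G).
\end{equation}
Serre asked whether it is injective as soon as the degrees $[k_i:k]$ have greatest common
divisor $1$ \cite[\S 2.4, Question 2]{serre}. We find the exact condition on $L$ under which
this holds for all classical groups. It involves more than the degrees.

Injectivity is known when $F$ is a number field, by Sansuc \cite{sansuc}, and over fields such
as $\C((t_1))\dots((t_n))$, by Ofek, Reichstein and Scavia \cite{ors}. Over any $F$, Black
\cite{black} proved it for simply connected and for adjoint classical groups, starting from the
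theorem of Bayer-Fluckiger and Lenstra on hermitian forms \cite{bl}. Bhaskhar \cite{bhaskhar}
used the norm principle to reach all reductive groups with components of types $A$, $B$ and $C$,
and Scavia \cite[Cor. 6.2]{scavia} added components of type $D$ defined by quadratic forms. On
the negative side, a zero-cycle of degree $1$ does not force a rational point on non-principal
homogeneous spaces \cite{florence1,parimala}, and Totaro's extension of the question to
zero-cycles of higher degree \cite{totaro} fails \cite{gs}.

Call $G$ \emph{classical} if the simple factors of its reductive quotient have type $A$, $B$,
$C$ or $D$, trialitarian forms being excluded. Call a finite extension \emph{strictly odd} if
its Galois closure has odd degree.

\begin{thm}\label{t1} The following conditions on $L$ are equivalent:
\begin{thlist}
\item The map \eqref{res} is injective for every extension $F/k$ and every classical
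$F$-group $G$.
\item The degrees $[k_i:k]$ have greatest common divisor $1$, and at least one $k_i$ is strictly
odd.
\end{thlist}
\end{thm}

The proof is in Section \ref{s2}, except for the necessity of the parity condition. That is the
main point, and it follows from a more precise statement. Let $G_0$ be the quotient of the split
group $\Spin_8\times\Spin_8$ by the diagonal copy of the centre of $\Spin_8$.

\begin{thm}\label{t2} Suppose that no $k_i$ is strictly odd. Let $G$ be one of the split groups
$G_0$, $\HSpin_{16}$, $E_8$. Then \eqref{res} fails to be injective for some finitely generated
regular extension $F/k$.
\end{thm}

Theorem \ref{t2} is proved in Section \ref{s3}. Injectivity would give a
$G$-equivariant rational map from a Weil restriction of $G$ to $G$. We show that such a map is
additive modulo reduced norms, and then degenerate it to a rational map between torsors under
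tori. Following Colliot-Th\'el\`ene--Sansuc \cite{cts} and Kahn \cite[\S 3.1]{kahn}, we replace
the latter by a homomorphism defined on an extension by a permutation torus. This leads to an
impossible congruence between Hurwitz quaternions.

For classical groups, Serre's question thus has a positive answer if the extensions are Galois:

\begin{cor}\label{c1} Two torsors under a classical $k$-group are isomorphic if they become so
over Galois extensions of $k$ whose degrees have greatest common divisor $1$.
\end{cor}

\begin{proof} One of the degrees is odd, so Theorem \ref{t1} applies.
\end{proof}

Without this hypothesis the answer is negative, and two extensions of the same degree may behave
differently. For example, the pair $\Q(\sqrt 2)$, $\Q(\cos 2\pi/7)$ satisfies Theorem
\ref{t1} (ii), whereas:

\begin{cor}\label{c2} There are a finitely generated regular extension $F/\Q$ and two
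non-isomorphic $F$-groups of type $E_8$ which become isomorphic over $F(\sqrt 2)$ and over
$F(\sqrt[3]{2})$.
\end{cor}

\begin{proof} Apply Theorem \ref{t2}, recalling that $E_8$ is its own automorphism group.
\end{proof}

\section{Proof of Theorem \ref{t1}}\label{s2}

We use two known results over a field $F$ of characteristic $0$.
\begin{itemize}
\item (Black \cite{black}.) A torsor under a simply connected or adjoint semisimple classical
group is trivial if it has a zero-cycle of degree $1$.
\item (Barquero--Merkurjev \cite[Th. 1.1]{bm}.) Let $H$ be a connected reductive group with all
components of type $A$, and let $f:H\to S$ be a homomorphism to a torus. Then
$N_{F'/F}f(H(F'))\subseteq f(H(F))$ for every finite extension $F'/F$.
\end{itemize}

Let $G$ be a classical reductive $F$-group. Write $G^\ad$ for its adjoint group, $G^\ssc$ for
the universal cover of $G^\ad$ and $\mu$ for the centre of $G^\ssc$. Let $\sA(F)$ be the image
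of the connecting homomorphism $G^\ad(F)\to H^1(F,\mu)$. It is also the kernel of
$H^1(F,\mu)\to H^1(F,G^\ssc)$.

\begin{lemma}\label{lnorm} Let $F'/F$ be a finite extension. Then
$4\Cor_{F'/F}\sA(F')\subseteq\sA(F)$. If $F'/F$ is strictly odd, then
$\Cor_{F'/F}\sA(F')\subseteq\sA(F)$.
\end{lemma}

\begin{proof} We may assume $G^\ad$ simple over $F$. In type $A$, embed $\mu$ in a permutation
torus $S$ and put $H=(G^\ssc\times S)/\mu$. By Hilbert 90, $\sA(F)$ is the image of $H(F)$ in
$(S/\mu)(F)/S(F)=H^1(F,\mu)$, and likewise over $F'$. Both claims then follow from the theorem
of Barquero and Merkurjev.

In the other types $4$ kills $\mu$, whence the first claim. Suppose that the Galois closure
$F''$ of $F'/F$ has odd degree, and let $x\in\sA(F')$. The restriction of $\Cor x$ to $F''$ is a
sum of conjugates of $x$, so it lies in $\sA(F'')$. Hence the $G^\ssc$-torsor induced by
$\Cor x$ has an $F''$-point. As $\mu$ is a $2$-group, $\Cor x$ also dies over the fixed field of
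a Sylow pro-$p$-subgroup for each odd prime $p$. This torsor therefore has a zero-cycle of
degree $1$, and it is trivial by Black's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}] (ii) $\Rightarrow$ (i). We argue as in
\cite{bhaskhar}, with Lemma \ref{lnorm} in place of the norm principle. The unipotent radical
does not affect $H^1$, so we may assume $G$ reductive. By twisting, it is enough to show that
\eqref{res} has trivial kernel. The field factors $F_j$ of $F\otimes L$ again satisfy (ii).

Let $x$ be in the kernel. Its image in $H^1(F,G^\ad)$ is trivial by Black's theorem, so $x$
comes from some $z\in H^1(F,Z)$, where $Z$ is the centre of $G$. Moreover $z_{F_j}$ lies in the
image of $\sA(F_j)$ for every $j$. By Lemma \ref{lnorm}, the class of $z$ in $H^1(F,Z)$ modulo
the image of $\sA(F)$ is killed by all the $4[F_j:F]$, hence by $4$. It is also killed by the
degree of a strictly odd $F_j$. So this class vanishes and $x$ is trivial.

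(i) $\Rightarrow$ (ii). The equation $N_{L/k}(y)=t$ defines a torsor under a torus over $k(t)$,
which has a point over each $k_i(t)$. By (i) it has a $k(t)$-point, and the $t$-adic valuation
shows that the degrees have greatest common divisor $1$. Since $G_0$ is classical, Theorem
\ref{t2} shows that some $k_i$ is strictly odd.
\end{proof}

\section{Equivariant rational maps}\label{s3}

Torsors are left torsors. A possibly disconnected reductive group is called \emph{anisotropic}
if it contains no copy of $\G_m$. We write $M^\vee$ for the dual of a lattice $M$.

\subsection{Preliminary lemmas} Let $\kappa$ be a field of characteristic $0$. We need two
standard facts.
\begin{itemize}
\item[(F)] A torsor under a linear $\kappa$-group which has a $\kappa((s))$-point has a
$\kappa$-point \cite{florence2}.
\item[(C)] If $R$ is a reductive $\kappa$-group, every element of $R(\kappa((s)))$ can be
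written $g_1\lambda(s)g_2$, with $g_1,g_2\in R(\kappa[[s]])$ and $\lambda$ a cocharacter defined
over $\kappa$. For $R$ connected this is the Cartan decomposition \cite{ahh}, and the general
case follows by (F).
\end{itemize}

The next two lemmas belong to the theory of loop torsors (compare \cite{gp}). We prove them in
the form that we need.

\begin{lemma}\label{lint} Let $R$ be a reductive $\kappa$-group and let $a,a'\in R(\kappa)$.
Suppose that $a^2=1$ and that the centraliser $Z_R(a)$ is anisotropic. If
$g\in R(\kappa((s)))$ satisfies $g(-s)=ag(s)a'$, then $g\in R(\kappa[[s]])$.
\end{lemma}

\begin{proof} Write $g=g_1\lambda(s)g_2$ as in (C) and put
$\lambda'=g_1(0)\lambda g_1(0)^{-1}$. Let $V$ be a faithful representation of $R$ and let
$\sL=V[[s]]$. The involution $v(s)\mapsto av(-s)$ preserves $\sL$ and $g\sL$. So $a$ preserves
the image of $\sL\cap s^{-n}g\sL$ in $V$, which is the sum of the weight spaces of $\lambda'$ of
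weight $\le n$. The stabiliser of this filtration in $R$ is the semidirect product of
$Z_R(\lambda')$ and a unipotent group. Having finite order, $a$ is conjugate into
$Z_R(\lambda')$ by a $\kappa$-point of this unipotent group. Thus $Z_R(a)$ contains a conjugate
of $\lambda'$, and $\lambda$ is trivial.
\end{proof}

Let $a_1,a_2\in R(\kappa)$ be commuting involutions with centraliser $Z$. Let $t_n=s_n^2$
($n=1,2$) be indeterminates. The \emph{loop twist} $R'$ of $R$ is the group over
$\kappa(t_1,t_2)$ whose points are the points $g$ of $R$ over $\kappa(s_1,s_2)$ such that
$s_n\mapsto -s_n$ sends $g$ to $a_nga_n^{-1}$. It contains the constant group $Z$.

\begin{lemma}\label{lloop} Suppose $Z$ anisotropic, and let
$\hat\kappa=\kappa((t_1))((t_2))$.\\
a) In any $g\in R'(\hat\kappa)$ one may set $s_2=0$ and then $s_1=0$. This defines a
homomorphism $R'(\hat\kappa)\to Z(\kappa)$, $g\mapsto\bar g$. The group $R'$ is anisotropic over
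$\hat\kappa$.\\
b) A $Z$-torsor over $\kappa$ is trivial if the induced $R'$-torsor has a $\hat\kappa$-point.
\end{lemma}

\begin{proof} We first treat the analogous statements for one involution $a$ and one variable
$t=s^2$. Lemma \ref{lint} gives $R'(\kappa((t)))\subseteq R(\kappa[[s]])$. A non-trivial
cocharacter $\lambda$ of $R'$ would give a non-integral point $\lambda(t)$, so a) follows.

For b), let $Y$ be the torsor. Let $\theta$ be the involution $[x,y]\mapsto[axa^{-1},y]$ of
$R\times^ZY$; its fixed locus is $Y$. The hypothesis gives a $\kappa((s))$-point $g$ of
$R\times^ZY$ with $g(-s)=\theta(g(s))$. By (F) we may identify $R\times^ZY$ with $R$, and then
$\theta(x)=axa'$ for some $a'\in R(\kappa)$. By Lemma \ref{lint}, $g(0)$ is defined, and it lies
in $Y(\kappa)$.

For two variables, twist $R$ by $a_1$ over $\kappa((t_1))$. The centraliser of $a_2$ in this
twist is the twist of $Z_R(a_2)$, which is anisotropic by what we have just proved. Now apply
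the one-variable case to $a_2$, and then to $a_1\in Z_R(a_2)$.
\end{proof}

\begin{lemma}\label{lnrd} Let $U$ be a connected semisimple group over a field $K$, such that
the kernel of its universal cover $\tilde U\to U$ is diagonalisable over $K$. Let $B$ be a
central division $K$-algebra of degree $d$, and let $\Delta\subset U$ be a prime divisor whose
function field splits $B$. Then $\Delta\equiv\dv\Nrd(b)\pmod{d\Div(U)}$ for some
$b\in B_{K(U)}^*$.
\end{lemma}

\begin{proof} By a theorem of Merkurjev \cite[Th. 6.4]{merk}, the $\tilde U$-equivariant
coherent sheaves on a $\tilde U$-variety generate its Grothendieck group of coherent sheaves,
because $\tilde U$ is simply connected. Apply this to $U\times S$, where $S$ is the
Severi--Brauer variety of $B$. An equivariant sheaf on $U\times S$ is the same as a sheaf on $S$
graded by the characters of the kernel of $\tilde U\to U$. So $K_0(U\times S)$ is generated by
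external products of line bundles on $U$ and sheaves on $S$. By Quillen's decomposition
\cite[\S 8, Th. 4.1]{quillen}, the Grothendieck group $K_0(U,B)$ of coherent
$B\otimes\sO_U$-modules is then generated by the $B\otimes\sL$, with $\sL$ a line bundle.

For a torsion $B\otimes\sO_U$-module $\sF$, let $\cyc\sF$ be $1/d$ times the divisor of the
underlying $\sO_U$-module. Since $K(\Delta)$ splits $B$, we can choose $\sF$ with
$\cyc\sF=\Delta$. As $\sF$ has rank $0$, its class in $K_0(U,B)$ equals that of $B\otimes\sG$
for a virtual torsion $\sO_U$-module $\sG$. By the localisation sequence,
$[\sF]-[B\otimes\sG]$ is the boundary of an element $b\in B_{K(U)}^*$ in the Grothendieck group
of torsion modules. Hence $\dv\Nrd(b)=\Delta-\cyc(B\otimes\sG)$, and the last term is divisible
by $d$.
\end{proof}

\subsection{Hurwitz quaternions} Let $\sH$ be the Hurwitz order, generated by
$\Z^4=\Z\langle 1,\bi,\bj,\bk\rangle$ and $(1+\bi+\bj+\bk)/2$. Let $\fp=(1+\bi)\sH$. This is a
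two-sided ideal, $\fp^2=2\sH$, and $\Pi=\sH/\fp$ is a field with four elements. For the scalar
product $\langle x,y\rangle=\re(x\bar y)$, the lattice $\fp$ is the root lattice of type $D_4$
and $\sH=\fp^\vee$ is the weight lattice. The cocharacter group of a split maximal torus $T_0$
of $G_0$ is therefore
\[\Lambda=\{(x,y)\in\sH\oplus\sH\mid x\equiv y \bmod\fp\}.\]
This is the $E_8$ lattice, so $\Lambda^\vee=\Lambda$. Its quotient by the coroot lattice
$\fp\oplus\fp$ is $\Pi$. We write $\pr:\Lambda\to\sH$ for the first projection and
$\delta:\sH\to\Lambda$ for the diagonal.

Let $Q=\{\pm1,\pm\bi,\pm\bj,\pm\bk\}$. Left and right multiplications by elements of $Q$ are
signed permutations with an even number of sign changes, so they lie in the Weyl group of $D_4$.
In the Weyl group of $G_0$, consider
\[\Gamma=\{(x,y)\mapsto(qx,\pm qy)\mid q\in Q\},\qquad w_0:(x,y)\mapsto(x\bi,y\bi).\]
The element $w_0$ commutes with $\Gamma$. We regard $Q$ as the diagonal subgroup of $\Gamma$.
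The only subgroups of $\Gamma$ which do not contain $-1$ are $1$, $\langle(1,-1)\rangle$ and
$\langle(-1,1)\rangle$. Every $e\in\End_\Gamma(\Lambda)$ has the form
$(x,y)\mapsto(xe_1,ye_2)$ with $e_1,e_2\in\sH$.

Fix a non-zero $\alpha\in\Hom(Q,\Z/2)$. If $M$ is a torsion-free $Q$-module and
$x\in(M/2)^Q$, let $\{x\}\in H^2(Q,M)$ be the Bockstein of $x\cup\alpha$. It is additive in $x$
and natural in $M$. Let $\chi_0:\Pi\to\Z/2$ be the map $x\mapsto 2\re x$. Viewing it as a linear
form on $\sH$ or on $\Lambda$, we get classes
\[\beta_0=\{\chi_0\}\in H^2(Q,\sH^\vee),\qquad \beta=\pr^*\beta_0\in H^2(Q,\Lambda^\vee).\]

\begin{lemma}\label{llat} a) If $e\in\End_\Gamma(\Lambda)$ factors through a permutation
$\Gamma$-lattice, then $e_1\in\fp^4$.\\
b) A $Q$-endomorphism of $\sH$ which factors through a free $\Z[Q]$-module is right
multiplication by an element of $\fp^2$.\\
c) If a subgroup $\Gamma'\subset\Gamma$ does not contain $-1$, then $1-w_0$ induces $0$ on
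$H^1(\Gamma',\Lambda^\vee)$.\\
d) We have $\beta_0\ne0$. Right multiplication by an element of $\fp$ pulls $\beta_0$ back to
$0$.
\end{lemma}

\begin{proof} For quaternions $x,u,v$ one has
\begin{equation}\label{eqsum}
\sum_{q\in Q}\langle x,qu\rangle qv=2x\bar uv.
\end{equation}
This gives b), since any map factoring through $\Z[Q]$ has this form with $u\in\fp$ and
$v\in\sH$.

a) A map factoring through $\Z[\Gamma/\Gamma']$ has the form
$z\mapsto\sum_{g\in\Gamma/\Gamma'}\langle z,gu\rangle gv$, with $u=(u_1,u_2)$ and $v=(v_1,v_2)$
in $\Lambda^{\Gamma'}$. If $\Gamma'$ contains $-1$ or $(-1,1)$, then $e_1=0$. If
$\Gamma'=\langle(1,-1)\rangle$, then $u_1,v_1\in\fp$ and $e_1=2\bar u_1v_1$ by \eqref{eqsum}. If
$\Gamma'=1$, then $e_1=4\bar u_1v_1$.

c) If $\Gamma'$ has order $2$, the group in question is $\fp/2\sH$. It is killed by right
multiplication by $1\pm\bi$.

d) The second claim holds because $\chi_0$ vanishes on $\fp$. In $\sH^\vee=\fp$, the form
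$\chi_0$ is represented by $2$. So $\beta_0$ is the image of $\alpha$ under the boundary map of
$0\to\fp\to\Z^4\to\Z/2\to0$, and it suffices to show that every cocycle $c:Q\to\Z^4$ has values
in $\fp$. As $-1$ is central, $2c(q)=(1-q)z$ with $z=c(-1)$. Taking $q=\bi,\bj$, we see that the
four coordinates of $z$ have the same parity. Thus $z\in2\sH$ and
$c(q)\in(1-q)\sH\subseteq\fp$.
\end{proof}

\subsection{An inner form of $G_0$}\label{sform} Let $\tilde k/k$ be a finite Galois extension
which splits $L$, with group $\fS$. Let $I$ be the $\fS$-set of $k$-homomorphisms
$L\to\tilde k$. The fields $\kappa$, $E$ and $K$ constructed below are regular over $k$, and a
tilde denotes their compositum with $\tilde k$.

Let $A\simeq(\Z/2)^2$ be the subgroup of $T_0[2]=\frac12\Lambda/\Lambda$ formed by the classes
of the $(x,x)$ with $x\in\fp^{-1}$. No root $\rho$ of $D_4$ is trivial on $A$, because
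$\fp^{-1}\bar\rho=\sH$ contains elements of real part $1/2$. So the centraliser of $A$ in $G_0$
has identity component $T_0$. Its group of components is the subgroup $W$ of the Weyl group
which fixes $A$ pointwise. This subgroup contains $\Gamma$ and $w_0$, since $q-1\in\fp$ for
$q\in Q$ and $2\fp^{-1}=\fp$. Let $W^\Gamma$ be the centraliser of $\Gamma$ in $W$.

We now twist $G_0$ three times.

First, let $N\subset Z_{G_0}(A)$ be the inverse image of $\Gamma$. Embed it in some $\GL_n$, and
twist $G_0$ by the generic fibre of $\GL_n\to N\backslash\GL_n$. Then $T_0$ becomes a torus $T$
whose splitting field has Galois group $\Gamma$. It is anisotropic, as $-1\in\Gamma$, and it
contains the constant group $A$. The components $Y_w$ of the centraliser of $A$ which are
defined over the ground field are those with $w\in W^\Gamma$. They are $T$-torsors. Extend
scalars to the function field $\kappa_0$ of their product, so that all of them become trivial.

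Secondly, embed $T$ in a torus $S$ whose character group is $\Z[\Gamma]$-free. Put
$\kappa=\kappa_0(S/T)$, and twist by the generic fibre $\xi\in H^1(\kappa,T)$ of $S\to S/T$. Let
$G_1$ be the resulting $\kappa$-group and let $E/\kappa$ be the splitting field of $T$. From now
on, $Y_w$ denotes a component of $Z_{G_1}(A)$. Since $tnt^{-1}=(1-w)(t)\,n$ for $t\in T$ and
$n\in Y_w$, we have
\begin{equation}\label{eqY}
[Y_w]=(1-w)\xi\in H^1(\kappa,T)\qquad(w\in W^\Gamma).
\end{equation}

Thirdly, choose a basis $a_1,a_2$ of $A$, and let $G$ be the loop twist of $G_1$ over
$K=\kappa(t_1,t_2)$. This is the meaning of $G$ for the rest of the section. Altogether, $G$ is
the twist of $G_0$ by a $G_0$-torsor $\zeta$ over $K$.

\begin{lemma}\label{lgen} If $e\in\End_\Gamma(\Lambda)$ and $e\xi=0$ over $\tilde\kappa$, then
$e_1\in\fp^4$.
\end{lemma}

\begin{proof} Over $\tilde\kappa_0$, the hypothesis gives a $T$-stable dense open $V\subset S$
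and a morphism $\psi:V\to T$ with $\psi(tv)=e(t)\psi(v)$. Let $M$ be the group of units of $V$
modulo constants, over the splitting field of $T$. It is an extension of a permutation lattice
by the character group of $S$, so it is a permutation lattice. By Rosenlicht's lemma every unit
is an eigenfunction of $T$. The transpose of $e$ is the composite of $\psi^*:\Lambda^\vee\to M$
and the weight map $M\to\Lambda^\vee$. Now apply Lemma \ref{llat} a).
\end{proof}

View $\gamma\in\Pi$ as a class of weights of the first factor $D_4$ of $G$, and let $B_\gamma$
be the division $K$-algebra underlying the corresponding Tits algebra \cite{tits}.

\begin{lemma}\label{ltits} For $\gamma\neq0$, we have
\[[B_\gamma]=b+(t_1)\cup\alpha_1+(t_2)\cup\alpha_2,\]
where $b\in\Br(\kappa)[2]$ and $\alpha_1,\alpha_2\in\Hom(\Gamma,\Z/2)$ restrict to a basis of
$\Hom(Q,\Z/2)$. In particular $B_\gamma$ has even index over $\tilde K$.
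\end{lemma}

\begin{proof} The group $A$ maps isomorphically onto $\fp^{-1}/\sH$ in the first adjoint factor
of $G_1$. Its inverse image in the simply connected cover is the elementary abelian $2$-group
$\fp^{-1}/\fp$. Twisting by the $A$-torsor $(t_1,t_2)$ adds to the Tits class the boundary of
this torsor for the sequence of Galois modules
\[0\to\sH/\fp\to\fp^{-1}/\fp\to\fp^{-1}/\sH\to0.\]
This sequence splits over $\Z$, so the boundary is a cup-product. We obtain the formula, with
$\alpha_n(q)=2\langle(q-1)x_n,\gamma\rangle$ for $q\in Q$, where $x_n\in\fp^{-1}$ represents
$a_n$. For each $x\in\fp^{-1}-\sH$, the map $q\mapsto(q-1)x$ is a bijection $Q/\pm1\to\Pi$.
Hence $\alpha_1$, $\alpha_2$ and $\alpha_1+\alpha_2$ are non-zero on $Q$.
\end{proof}

\subsection{Additivity} The kernel $\mu$ of the universal cover of $G$ is $\Pi\otimes\mu_2$. For
any field $F\supseteq K$ we thus have a connecting homomorphism
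\[\nu:G(F)\to H^1(F,\mu)=\Pi\otimes F^*.\]
Let $\mathcal N(F)$ be the subgroup of $\Pi\otimes F^*$ generated by the $\gamma\otimes z$, where
$\gamma\neq0$ and $z$ is a reduced norm of $B_\gamma\otimes F$.

Let $U=R_{K\otimes L/K}G$. Over $\tilde K$ it becomes $G^I$, with generic point
$(g_a)_{a\in I}$.

\begin{prop}\label{padd} For any rational map $m:U\tto G$, there are
$c\in\Pi\otimes\tilde K^*$ and $\phi_a\in\End_\Z(\Pi)$ such that
\[\nu(m)\equiv c+\sum_{a\in I}\phi_a\nu(g_a)\pmod{\mathcal N(\tilde K(U))}.\]
\end{prop}

\begin{proof} Let $\Delta$ be a prime divisor of $U_{\tilde K}$ at which $\nu(m)$ has a non-zero
residue $\gamma\in\Pi$. We claim that $\tilde K(\Delta)$ splits $B_\gamma$. Apply (C) to $m$
over the completion at $\Delta$. It shows that $\gamma$ is the class of a cocharacter $\lambda$
of $G$ defined over $\tilde K(\Delta)$. Choose a maximal torus over this field which contains
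$\lambda$. The Galois group acts on its cocharacters through the Weyl group. So the scalar
product turns the first component of $\lambda$ into a Galois-invariant weight of class $\gamma$.
In the irreducible representation which has this weight as an extremal weight, the weight space
is a line. The projector on this line is a rational idempotent of reduced rank $1$ in the Tits
algebra of the representation, and the claim follows.

By Lemmas \ref{lnrd} and \ref{ltits}, some element of $\mathcal N(\tilde K(U))$ has residue
$\gamma$ at $\Delta$ and no other residue. So $\nu(m)$ is congruent to an element of
$H^1_{\text{\'et}}(U_{\tilde K},\mu)$. Modulo $H^1(\tilde K,\mu)$, this group injects into the
geometric one, which is $\Hom(\mu^I,\mu)$. The latter is exhausted by the classes
$\sum\phi_a\nu(g_a)$.
\end{proof}

\subsection{Degeneration to tori} Let $G$ act on $U$ by left translations. Suppose that
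$m:U\tto G$ is a $G$-equivariant rational map defined over $K$.

The Lie algebra of $G_1$ is the sum of that of $T$ and of $\fn=\fn_1\oplus\fn_2\oplus\fn_3$,
where $(a_1,a_2)$ acts on the three summands by $(-1,1)$, $(1,-1)$ and $(-1,-1)$. Choose a
family $(w_a)_{a\in I}$ of elements of $W^\Gamma$, and set
\[X=\prod_{a\in I}(Y_{w_a}\times\fn),\qquad\Omega=\tilde\kappa(X),\qquad
\hat\Omega=\Omega((t_1))((t_2)).\]
Let $(h_a,y_{a1},y_{a2},y_{a3})_{a\in I}$ be the generic point of $X$. The formula
\[g_a=h_a\exp(s_1y_{a1}+s_2y_{a2}+s_1s_2y_{a3})\]
defines a point of $G(\hat\Omega)$ with $\bar g_a=h_a$.

The family $(g_a)$ is a generic point of $U_{\tilde K}$. Indeed, a non-zero element of
$\tilde\kappa[G_1^I][s_1,s_2]$ has a non-zero Taylor expansion along $\prod Y_{w_a}$, in the
normal coordinates given by $\exp$. Our substitution sends distinct monomials in $s$ and $y$ to
distinct monomials. Thus we get an embedding
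\begin{equation}\label{eqemb}
\tilde K(U)\hookrightarrow\hat\Omega.
\end{equation}

By Lemma \ref{lloop} a), $m$ has a reduction $\bar m\in Z_{G_1}(A)(\Omega)$. This is a rational
map
\[\bar m:X_{\tilde\kappa}\tto Y_w\quad\text{for some }w\in W^\Gamma.\]
Left translation by $T(\kappa)$ on the $h_a$ is compatible with \eqref{eqemb}, and $T(\kappa)$
is dense in $T$. So $\bar m$ is $T$-equivariant. If $\sigma\in\fS$ preserves the family $(w_a)$,
it acts on $\Omega$ through its action on $\tilde k$ and by permuting the factors of $X$. This
action is also compatible with \eqref{eqemb}, so $\sigma$ fixes $\bar m$.

Over $\tilde E$, the variety $X$ is the product of a split torus and an affine space. Putting
$D=\tilde E(X)^*/\tilde E^*$, we have an exact sequence
\[0\to(\Lambda^\vee)^I\to D\to\Div(X_{\tilde E})\to0.\]
Any point $h\in Y_{w'}(\Omega)$ defines a $\Gamma$-homomorphism $h^*:\Lambda^\vee\to D$, and the
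first map above is $(h_a^*)_a$. For a $Q$-stable set $\Sigma$ of prime divisors, let
$D_\Sigma\subseteq D$ consist of the functions with divisor supported on $\Sigma$. Since
$D/D_\Sigma$ is a permutation module,
\begin{equation}\label{eqinj}
H^2(Q,D_\Sigma)\to H^2(Q,D)\text{ is injective.}
\end{equation}

\begin{prop}\label{pbeta} There are classes $\beta_a\in H^2(Q,\Lambda^\vee)[2]$, independent of
the family $(w_a)$, such that
\begin{equation}\label{eqbeta}
\bar m^*\beta=\sum_{a\in I}h_a^*\beta_a\quad\text{in }H^2(Q,D).
\end{equation}
Moreover $\beta_a$ depends only on the $\fS$-orbit of $a$, and $\sum_a\beta_a=\beta$.
\end{prop}

\begin{proof} For $z\in\hat\Omega^*$ with leading coefficient $z_0\in\Omega^*$, put
$\theta(z)=\{z_0\}\in H^2(Q,D)$. This is the image of the quaternion algebra
$(z_0)\cup\alpha\in H^2(Q,\tilde E(X)^*)$. The homomorphism $\theta$ kills squares and
$\tilde K^*$.

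It also kills the reduced norms of $B_\gamma\otimes\hat\Omega$ for $\gamma\ne0$. Such a norm $z$
satisfies $(z)\cup[B_\gamma]=0$ in $H^3(\hat\Omega,\Z/2)$. Write $z=z_0t_1^{n_1}t_2^{n_2}$
modulo squares, and use Lemma \ref{ltits}. The coefficient of $(t_1)\cup(t_2)$ is
$n_1\alpha_2+n_2\alpha_1$, so $n_1$ and $n_2$ are even. The coefficients of $(t_1)$ and $(t_2)$
now give $(z_0)\cup\alpha_1=(z_0)\cup\alpha_2=0$. Hence $\theta(z)=0$.

Next let $g\in G(\hat\Omega)$ have reduction $\bar g\in Y_{w'}(\Omega)$, and let
$\chi\in\Hom(\Pi,\Z/2)$. We claim that
\[\theta(\chi\nu(g))=\bar g^*\{\chi\}.\]
The image of a leading coefficient in $D/2$ may be computed over $\tilde E(X)((s_1))((s_2))$,
where $G=G_1$. There $\nu(g)=\nu(\bar g)$ by Hensel's lemma. Write $\bar g=hn$ with
$n\in Y_{w'}(E)$ and $h\in T(\tilde E(X))=\Lambda\otimes\tilde E(X)^*$. Then $\nu(n)$ is
constant, and $\nu(h)$ is the image of $h$ in $\Pi\otimes\tilde E(X)^*$. This proves the claim.

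Applying $\theta\circ\chi_0$ to Proposition \ref{padd}, we get \eqref{eqbeta} with
$\beta_a=\{\chi_0\phi_a\}$.

For the last assertions, take all $w_a=1$. Then $\bar m$ is fixed by $\fS$, so
\eqref{eqinj} with $\Sigma=\emptyset$ gives $\beta_{\sigma a}=\beta_a$. Now let $\Sigma$ be the
set of $T$-stable prime divisors. Then $D_\Sigma$ consists of the eigenfunctions of $T$, and the
weight map $D_\Sigma\to\Lambda^\vee$ is a left inverse of $\bar m^*$ and of each $h_a^*$. By
\eqref{eqinj}, the equality \eqref{eqbeta} holds in $H^2(Q,D_\Sigma)$. Its image under the
weight map is $\beta=\sum\beta_a$.
\end{proof}

\begin{prop}\label{pmain} If there is a $G$-equivariant rational map $U\tto G$ over $K$, then
some $k_i$ is strictly odd.
\end{prop}

\begin{proof} By Proposition \ref{pbeta} and Lemma \ref{llat} d),
$\sum_a\delta^*\beta_a=\beta_0\neq0$. So there is an $\fS$-orbit of odd cardinality on which
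$\delta^*\beta_a\ne0$. It is the set of embeddings of some $k_i$. Suppose that this $k_i$ is not
strictly odd. Then some $\tau\in\fS$ exchanges two distinct elements $a,b$ of the orbit. Take
$w_a=w_b=w_0$ and all other members of the family equal to $1$. The resulting map
$\bar m:X_{\tilde\kappa}\tto Y_w$ is fixed by $\tau$. We let
$\Gamma_\tau=\Gamma\times\langle\tau\rangle$ act on $\tilde E$ and on $D$, and on $\Lambda$
through $\Gamma$.

\emph{Step 1: replacing $\bar m$ by a homomorphism.} Let $\Sigma$ be the finite set of prime
divisors which occur in the divisors of the $\bar m^*\chi$, $\chi\in\Lambda^\vee$. Dualising
$D_\Sigma$, we get an exact sequence of $\Gamma_\tau$-lattices
\[0\to P\to\Lambda'\to\Lambda^I\to0,\qquad \Lambda'=D_\Sigma^\vee,\quad P=\Z[\Sigma].\]
The transpose of $\bar m^*$ is a $\Gamma_\tau$-homomorphism $f:\Lambda'\to\Lambda$.

The basis element of $P$ attached to $\Delta\in\Sigma$ has non-zero image under $f$, and this
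image is fixed by the stabiliser of $\Delta$. Hence the projection of this stabiliser to
$\Gamma$ does not contain $-1$. This has two consequences.

First, $P$ is free over $\Z[Q]$. So the inclusion $\iota_a:\Lambda\to\Lambda^I$ lifts to a
$Q$-homomorphism $j:\Lambda\to\Lambda'$.

Secondly, by Shapiro's lemma and inflation,
$\Ext^1_{\Gamma\times\langle\tau^2\rangle}(\Lambda,P)$ is a sum of groups
$H^1(\Gamma',\Lambda^\vee)$ with $-1\notin\Gamma'\subset\Gamma$. By Lemma \ref{llat} c),
$\iota_a(1-w_0)$ therefore lifts to a $(\Gamma\times\langle\tau^2\rangle)$-homomorphism
$\ell:\Lambda\to\Lambda'$. Put
\[e=f\ell\in\End_\Gamma(\Lambda).\]

\emph{Step 2: $e_1\in\fp-\fp^2$.} The $Q$-endomorphism $\pr\circ fj\delta$ of $\sH$ is right
multiplication by some $u\in\sH$. By \eqref{eqinj}, the equality \eqref{eqbeta} holds in
$H^2(Q,D_\Sigma)$. Pulling it back by $j\delta$ gives $u^*\beta_0=\delta^*\beta_a\ne0$. So
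$u\notin\fp$ by Lemma \ref{llat} d). On the other hand, $\ell-j(1-w_0)$ has values in $P$. By
Lemma \ref{llat} b),
\[e_1\equiv(1-\bi)u\pmod{\fp^2}.\]

\emph{Step 3: comparing torsors.} The inverse image of $D_\Sigma$ in $\tilde E(X)^*$ is an
extension of $D_\Sigma$ by $\tilde E^*$. It has a class
\[\eta\in\Ext^1_{\Gamma_\tau}(D_\Sigma,\tilde E^*)
=H^1(\Gamma_\tau,\Lambda'\otimes\tilde E^*).\]
Recall that the class of a torsor under a torus is that of its group of units over a splitting
field, viewed as an extension of the character group by the constants. (A universal sign plays
no role here.) By \eqref{eqY}, we get $f\eta=(1-w)\xi$. Likewise, the image of $\eta$ in
$H^1(\Gamma_\tau,\Lambda^I\otimes\tilde E^*)$ is the class of the product of the components that
we chose. That torsor is induced from $Y_{w_0}$ by $\iota_a+\iota_b$, so its class is
$(\iota_a+\iota_b)(1-w_0)\xi$.

Now $\ell+\tau\ell$ is a $\Gamma_\tau$-equivariant lift of $(\iota_a+\iota_b)(1-w_0)$, and
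$H^1(\Gamma_\tau,P\otimes\tilde E^*)=0$ by Hilbert 90. It follows that
$\eta=(\ell+\tau\ell)\xi$. As $f\tau=f$, we conclude that
\[(1-w)\xi=2e\xi.\]

On the first factor, $w$ is right multiplication by a unit $v$ of $\sH$. Lemma \ref{lgen} gives
$1-v\equiv2e_1\pmod{\fp^4}$. By Step 2, $1-v$ is then a non-zero element of $\fp^3$, so its
reduced norm is at least $8$. But $v$ has reduced norm $1$, so that of $1-v$ is at most $4$.
This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{t2}} Let $F=K(G\backslash U)$, a finitely generated regular
extension of $k$. Let $\sT$ be the generic fibre of $U\to G\backslash U$. A trivialisation of
this $G$-torsor is the same as a $G$-equivariant rational map $U\tto G$. So $\sT$ is non-trivial
by Proposition \ref{pmain}. Over each $k_i$ there is an equivariant projection $U\to G$, so
$\sT$ becomes trivial over $F\otimes L$. Twisting by $\zeta$ identifies $H^1(-,G)$ with
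$H^1(-,G_0)$. This proves the theorem for $G_0$.

Let now $R_0$ be the split group $E_8$. As $\Lambda$ is the $E_8$ lattice, $G_0$ is the subgroup
of $R_0$ attached to the roots in $\fp\oplus\fp$. Its centre $A'$ is isomorphic to $(\Z/2)^2$,
and these are exactly the roots which are trivial on $A'$. Hence $G_0$ is the identity component
of $Z_{R_0}(A')$. The centraliser in $E_8$ of a non-trivial element of $A'$ has $48+64=112$
roots, and is $\HSpin_{16}$. So the same description of $G_0$ holds for $R_0=\HSpin_{16}$, and
we treat both cases together.

Let $R$ be the twist of $R_0$ by $\zeta$ and let $Z=Z_R(A')$, so that $Z^0=G$. By \eqref{eqemb}
and Lemma \ref{lloop} a), $Z$ is anisotropic over $F$.

The induced torsor $Z\times^G\sT$ is non-trivial. Otherwise $Z_1\times^G\sT$ would have an
$F$-point for some component $Z_1$ of $Z$, necessarily defined over $K$. Since $\sT$ is trivial
over $K(U)$, the torsor $Z_1$ would have a $K(U)$-point. Now $U$ has a smooth rational point, so
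$K(U)$ embeds in a field of iterated Laurent series over $K$. By (F), $Z_1$ would have a
$K$-point $z$. Translation by $z^{-1}$ would then give an $F$-point of $\sT$.

Finally, let $R'$ be the loop twist of $R_F$ with respect to a basis of $A'$, over
$F'=F(u_1,u_2)$. By Lemma \ref{lloop} b), the $R'$-torsor induced by $\sT$ is non-trivial. It
becomes trivial over $F'\otimes L$. As $R'$ is the twist of $R_0$ by an $R_0$-torsor, the map
\eqref{res} is not injective for $R_0$ over $F'$.\qed

\section{Remaining questions}

The implication (ii) $\Rightarrow$ (i) of Theorem \ref{t1} is proved here only for classical
groups.

\begin{qn} Does condition (ii) imply that \eqref{res} is injective for every connected linear
group?
\end{qn}

Theorem \ref{t2} shows that $E_8$ requires the parity condition. The argument of Section
\ref{s2} says nothing about its sufficiency for that group, since the centre is trivial.

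Our two $E_8$-torsors stay non-trivial over $F'\otimes L$: by \eqref{eqemb} and Lemma
\ref{lloop} a), the group $R'$ stays anisotropic there. So the following case of Serre's
question is not settled by this note.

\begin{qn} Is a torsor under the split group $E_8$ trivial if it has a zero-cycle of degree $1$?
\end{qn}

\begin{thebibliography}{II}
\bibitem{ahh} J. Alper, J. Heinloth, D. Halpern-Leistner {\it Cartan--Iwahori--Matsumoto
decompositions for reductive groups}, Pure Appl. Math. Q. {\bf 17} (2021), 593--604.
\bibitem{bm} P. Barquero, A. Merkurjev {\it Norm principle for reductive algebraic groups},
{\it in} Algebra, arithmetic and geometry (Mumbai, 2000), Tata Inst. Fund. Res. Stud. Math.
{\bf 16}, 2002, 123--137.
\bibitem{bl} E. Bayer-Fluckiger, H. W. Lenstra, Jr. {\it Forms in odd degree extensions and
self-dual normal bases}, Amer. J. Math. {\bf 112} (1990), 359--373.
\bibitem{bhaskhar} N. Bhaskhar {\it On Serre's injectivity question and norm principle},
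Comment. Math. Helv. {\bf 91} (2016), 145--161.
\bibitem{black} J. Black {\it Zero cycles of degree one on principal homogeneous spaces},
J. Algebra {\bf 334} (2011), 232--246.
\bibitem{cts} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc {\it La $R$-\'equivalence sur les tores},
Ann. Sci. \'Ec. Norm. Sup. {\bf 10} (1977), 175--229.
\bibitem{florence1} M. Florence {\it Z\'ero-cycles de degr\'e un sur les espaces homog\`enes},
Int. Math. Res. Not. (2004), no. 54, 2897--2914.
\bibitem{florence2} M. Florence {\it Points rationnels sur les espaces homog\`enes et leurs
compactifications}, Transform. Groups {\bf 11} (2006), 161--176.
\bibitem{gp} P. Gille, A. Pianzola {\it Torsors, reductive group schemes and extended affine Lie
algebras}, Mem. Amer. Math. Soc. {\bf 226} (2013), no. 1063.
\bibitem{gs} R. Gordon-Sarney, V. Suresh {\it Totaro's question on zero-cycles on torsors},
Duke Math. J. {\bf 167} (2018), 385--395.
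\bibitem{kahn} B. Kahn {\it Algebraic tori as Nisnevich sheaves with transfers}, Ann. Fac. Sci.
Toulouse Math. {\bf 23} (2014), 699--715.
\bibitem{merk} A. S. Merkurjev {\it Comparison of the equivariant and the standard $K$-theory of
algebraic varieties}, St. Petersburg Math. J. {\bf 9} (1998), 815--850.
\bibitem{ors} D. Ofek, Z. Reichstein, F. Scavia {\it Finite abelian subgroups of algebraic
groups}, {\tt arXiv:2608.01595}.
\bibitem{parimala} R. Parimala {\it Homogeneous varieties---zero-cycles of degree one versus
rational points}, Asian J. Math. {\bf 9} (2005), 251--256.
\bibitem{quillen} D. Quillen {\it Higher algebraic $K$-theory I}, Lect. Notes in Math.
{\bf 341}, Springer, 1973, 85--147.
\bibitem{sansuc} J.-J. Sansuc {\it Groupe de Brauer et arithm\'etique des groupes alg\'ebriques
lin\'eaires sur un corps de nombres}, J. reine angew. Math. {\bf 327} (1981), 12--80.
\bibitem{scavia} F. Scavia {\it The norm principle for extended Clifford groups},
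{\tt arXiv:2609.30607}.
\bibitem{serre} J.-P. Serre {\it Cohomologie galoisienne: progr\`es et probl\`emes}, S\'eminaire
Bourbaki, exp. 783, Ast\'erisque {\bf 227} (1995), 229--257.
\bibitem{tits} J. Tits {\it Repr\'esentations lin\'eaires irr\'eductibles d'un groupe r\'eductif
sur un corps quelconque}, J. reine angew. Math. {\bf 247} (1971), 196--220.
\bibitem{totaro} B. Totaro {\it Splitting fields for $E_8$-torsors}, Duke Math. J. {\bf 121}
(2004), 425--455.
\end{thebibliography}
\end{document}
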